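\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Qpb}{\overline{\Q}_p}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\Ht}{\widetilde{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\cY}{\mathscr{Y}}
\newcommand{\cZ}{\mathscr{Z}}
\newcommand{\cR}{\mathscr{R}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cI}{\mathscr{I}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
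\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}

\title[A $p$-adic Jacquet--Langlands correspondence at all places]{Eigenvectors in the completed cohomology of Shimura curves and a $p$-adic Jacquet--Langlands correspondence at all places}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $D$ be a quaternion algebra over a totally real field, split at no more than one real place. We determine the systems of Hecke eigenvalues which have an eigenvector in the completed cohomology attached to $D$, at any given tame level. They are the pro-modular systems which satisfy the expected local conditions away from $p$. There is no hypothesis on $p$, on the ramification of $D$ above $p$, or on the image of the Galois representation. This gives optimal level lowering and raising, a $p$-adic Jacquet--Langlands correspondence which may change $D$ above $p$, and a non-zero eigenspace at every point of the big Hecke algebra.
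\end{abstract}
\maketitle

\section{Introduction}
Let $F$ be a totally real field, $p$ a prime, and $D$ a quaternion algebra over $F$ which is split at no more than one real place. For a tame level $U^p=\prod_{w\nmid p}U_w$, write $\Ht_D(U^p)$ for the completed cohomology \cite{Em1} of the associated Shimura curves (in degree one) or finite sets (in degree zero). The purpose of this paper is to say exactly which systems of Hecke eigenvalues \emph{occur} in this space, meaning that they have a non-zero eigenvector.

Our starting point is Newton's paper \cite{Ne1}. It treats Shimura curves for which $D$ is split above $p$, and eigensystems with irreducible residual representation. Newton proves an analogue of Mazur's principle, and a Jacquet--Langlands correspondence which changes $D$ at two places prime to $p$, with Iwahori level on one side and maximal level on the other. For related results on eigenvarieties see \cite{Ch1,Bir,Ne2}.

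To go further one has to produce eigenvectors. Completed homology is not finitely generated over the Hecke algebra, so a point of the Hecke algebra has no formal reason to occur. Howe \cite{How} raises this problem for the quaternion algebra over $\Q$ ramified at $p$ and $\infty$. When $p$ splits completely in $F$ it can be approached through the $p$-adic Langlands correspondence for $\GL_2(\Q_p)$ \cite{Em2,Pan}; see \cite{Sch,DPS} for algebras ramified at $p$. Another approach uses Gelfand--Kirillov dimension \cite{GN,BHHMS,DL}. It gives the stronger conclusion of faithful flatness, when $p$ is unramified in $F$ and the residual representation satisfies genericity and Taylor--Wiles conditions. Similarly, level raising on Shimura curves usually rests on Ihara's lemma, proved in \cite{MS} for residual representations with large image. We need none of these hypotheses.

Call a continuous semisimple representation $\rho:G_F\to\GL_2(\Qpb)$ \emph{pro-modular} if it comes from a point of the big Hecke algebra of Hilbert cusp forms of some tame level (see \S\ref{types}). Every system of eigenvalues occurring in some $\Ht_D(U^p)$ is attached to such a $\rho$. The main results are as follows.

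\subsection{Level lowering and level raising}
For a finite place $w\nmid p$ define a smooth representation $\pi_{D_w}(\rho)$ of $D_w^\times$. Let $\epsilon$ be the cyclotomic character. If $\rho|_{G_{F_w}}\cong\chi\oplus\chi\epsilon^{-1}$, take the principal series with constituents $\chi\circ\det$ and $\mathrm{St}\otimes\chi$ when $D_w$ is split, and take $\chi\circ\Nrd$ when it is not. In all other cases take the irreducible representation given by the local Langlands and Jacquet--Langlands correspondences, or $0$ if the transfer to $D_w^\times$ does not exist.

\begin{main}\label{A}
A pro-modular representation $\rho$ occurs in $\Ht_D(U^p)$ if and only if $\pi_{D_w}(\rho)^{U_w}\neq0$ for every finite place $w\nmid p$.
\end{main}

Passing from Iwahori level to maximal level at one place, we recover Newton's form of Mazur's principle for completed cohomology, without its hypotheses on $D_p$, on the residual representation and on Frobenius. Theorem \ref{A} allows $p=2$, and it allows $\rho$ itself to be reducible.

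\subsection{The correspondence at all places}
The condition in Theorem \ref{A} does not involve the places above $p$ or $\infty$. This leads to the following correspondence.

\begin{main}\label{B}
Let $D$ and $D'$ be quaternion algebras, each split at no more than one real place. Let $Q$ be a finite set of finite places prime to $p$ at which $D$ is split and $D'$ is not, and suppose that $D_w\cong D'_w$ for all other finite $w\nmid p$. Let $U^p$ and $V^p$ be tame levels for $D$ and $D'$ which agree outside $Q$, with $U_q$ Iwahori and $V_q$ maximal for $q\in Q$. Then the same systems of eigenvalues occur in $\Ht_{D'}(V^p)$ and in $\Ht_D(U^p)^{Q\text{-}\mathrm{new}}$.
\end{main}

As in \cite{Ne1}, the new subspace is the common kernel of the two trace maps at each $q\in Q$. Newton's bijection is the case where $\#Q=2$, both algebras are split above $p$ and at the same real place, and the residual representation is irreducible. In Theorem \ref{B} the set $Q$ may be empty, and $D_p$ and $D'_p$ are unrelated.

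\subsection{Points of the Hecke algebra}
Let $\T$ be a local factor of the big Hecke algebra of $\Ht_D(U^p)$, and let $M$ be the corresponding summand of completed homology.

\begin{main}\label{C}
Every continuous homomorphism $\T\to\Qpb$ occurs in $\Ht_D(U^p)$. For every ideal $I\subset\T$, the annihilator of $M/IM$ lies in the integral closure of $I$. In particular $\T/p$ acts on $M/pM$ with nilpotent kernel.
\end{main}

These theorems concern the existence of eigenvectors. We do not compare the eigenspaces as representations of the groups at $p$, as the exact sequences of \cite{Ne1} do when those groups agree, and we do not treat Shimura varieties of higher dimension.

\subsection{The method}
By admissibility, it is enough to find eigenvectors modulo $p^n$ whose orders tend to infinity. The $q$-expansion principle provides them among Hilbert modular forms. We move them to one definite quaternion algebra by restricting to the Igusa tower over the local rings at supersingular points. This develops the idea of Serre \cite{Ser} and Howe \cite{How} of evaluating modular forms along a supersingular isogeny class. We then change the algebra one place at a time. Restriction to the basic locus leads from a curve to a definite algebra at any finite place; compare the use of \v{C}erednik's uniformisation in \cite{Sch}. To go in the other direction we add and remove an auxiliary prime depending on $n$, in the manner of Ribet \cite{Rib}. Each step loses a power of $p$ which is independent of $n$ and of that prime.

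Level lowering modulo $p^n$ with bounded loss is due to Dotto and Thorne \cite{DT}, building on \cite{BLR,Jar} and on work of Khare and Thorne. Lemma \ref{CH} and Proposition \ref{lower} are versions of their arguments. Lemma \ref{sc} is a version of a congruence argument of Scholze \cite{Sch}; see also \cite{EP}. We prove the forms that we need.

\section{Preliminaries}
\subsection{Notation}
Fix an isomorphism $\Qpb\cong\mathbb{C}$. Let $E\subset\Qpb$ be a finite extension of $\Q_p$, which we enlarge whenever convenient, with integers $\OO$ and uniformiser $\varpi$. Put $\Lambda_n=\OO/p^n$. For an $\OO$-module $V$ killed by a power of $p$, let $e(V)$ be the least $e\geq0$ with $p^eV=0$. This is subadditive in exact sequences. For a finite place $w$ we write $I_w\subset G_w\subset G_F$ for the inertia and decomposition groups, and $\phi_w$ for a lift of geometric Frobenius.

Every quaternion algebra below is either \emph{definite} (split at no real place) or \emph{indefinite} (split at exactly one). Two algebras are \emph{$v$-neighbours} if their sets of ramified finite places differ exactly in $v$. One of them is then definite and the other indefinite, and we identify their finite adelic groups away from $v$.

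Levels $U=U_pU^p\subset D_f^\times$ are products of local factors, and $U_p$ is always small enough that there are no elliptic points. If $D$ is definite, put $X_D(U)=D^\times\backslash D_f^\times/U$ and $H_D(U,A)=H^0(X_D(U),A)$. If $D$ is indefinite, let $X_D(U)$ be the Shimura curve over $F$, with its cusps if $D=M_2(\Q)$, and put $H_D(U,A)=H^1(X_D(U)_{\overline F},A)$. Define
\[H_D(U^p,A)=\varinjlim_{U_p}H_D(U_pU^p,A),\qquad \Ht_D(U^p)=\varprojlim_nH_D(U^p,\Lambda_n).\]
Each $H_D(U,\OO)$ is free with reduction $H_D(U,\Lambda_n)$, so $\Ht_D(U^p)$ is the $p$-adic completion of $H_D(U^p,\OO)$. It is an admissible representation of $D_p^\times$ \cite[Theorem 2.2.11]{Em1}. (For $M_2(\Q)$ it is a closed subrepresentation of the completed cohomology of the open curves.)

Let $T_w$ and $S_w$ be the usual Hecke operators. We choose the sign convention for canonical models so that the congruence relation reads
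\begin{equation}\label{ES}\phi_w^2-T_w\phi_w+\N w\,S_w=0.\end{equation}
The letter $\pi$ denotes a cuspidal automorphic representation of $\GL_2$ over $F$, of parallel weight two and with central character of finite order. Let $\pi^D$ be the finite part of its transfer to $D$, and $\rho_\pi$ its Galois representation. If $D$ is indefinite then $H_D(U,\Qpb)=\bigoplus_\pi(\pi^D)^U\otimes\rho_\pi$. If $D$ is definite then $H_D(U,\Qpb)$ is the sum of the $(\pi^D)^U$ and the functions which factor through $\Nrd$.

We normalise the local Langlands correspondence so that $\chi\circ\det$ corresponds to $\chi\oplus\chi\epsilon^{-1}$. Then $\pi_v$ corresponds to the Frobenius semisimple Weil--Deligne representation of $\rho_\pi|_{G_v}$. We use this for $v\nmid p$ \cite{Ca2,Tay}, and for $v\mid p$ when $\pi_v$ is supercuspidal \cite{Sai}.

\subsection{Systems of eigenvalues}\label{points}
Fix a finite set $S$ of finite places containing those above $p$, and let $S^p$ be the subset of places prime to $p$. Unless we say otherwise, algebras are split and levels are maximal outside $S$. Fix a semisimple $\rhobar:G_{F,S}\to\GL_2(\OO/\varpi)$, and let $R$ be the universal deformation ring of the associated two-dimensional determinant \cite{Ch2}. This is a complete Noetherian local $\OO$-algebra. It is topologically generated by the elements $T_w=\tr\phi_w$ and $S_w=\det\phi_w/\N w$, for $w$ outside any finite set containing $S$. It acts on the direct summands $H_D(U^p,\OO)_{\rhobar}$ and $\Ht_D(U^p)_{\rhobar}$.

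A \emph{point} is a continuous $\OO$-algebra homomorphism $\lambda:R\to\Qpb$, or equivalently a semisimple representation $\rho_\lambda$ of $G_{F,S}$ with residual representation $\rhobar$. Every eigensystem in $\Ht_D(U^p)$ is a point for some $\rhobar$. When discussing a particular point we assume that it has values in $\OO$. We give the set of points its Zariski topology. The sets whose closures we take are stable under $\Gal(\Qpb/E)$ for large $E$. Neither these closures nor the property of occurring changes if we enlarge $E$ or $S$.

For $w\nmid p$ put
\[\delta_w=\N w\,(\tr\phi_w)^2-(\N w+1)^2\det\phi_w\in R.\]
Thus $\lambda(\delta_w)=0$ if and only if the eigenvalues of $\rho_\lambda(\phi_w)$ have ratio $\N w^{\pm1}$. For $w\notin S$ we have $\delta_w=\N w\,(T_w^2-(\N w+1)^2S_w)$. This operator kills functions which factor through $\Nrd$, and kills $H^0$ of a Shimura curve.

Borrowing a term from \cite{Ne2}, call $\lambda$ \emph{very Eisenstein} if $\rho_\lambda\cong\chi\oplus\chi\epsilon^{-1}$. If $\lambda$ is not very Eisenstein, then $\lambda(\delta_{w_0})\neq0$ for some $w_0\notin S$. Indeed, otherwise Chebotarev's theorem gives $\rho_\lambda\otimes\rho_\lambda^\vee\cong1\oplus1\oplus\epsilon\oplus\epsilon^{-1}$, so that $\rho_\lambda$ is a sum of two characters with ratio $\epsilon$.

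\subsection{Types}\label{types}
Let $w\nmid p$. The \emph{type} of a two-dimensional representation of $G_w$, with Weil--Deligne representation $(r,N)$, is the isomorphism class of $(r|_{I_w},N)$. It is \emph{special} if $N\neq0$. A point $\lambda$ is \emph{degenerate at $w$} if $\rho_\lambda|_{G_w}\cong\chi\oplus\chi\epsilon^{-1}$ for some $\chi$. A type is \emph{compatible} with $\lambda$ if it is the type of $\rho_\lambda|_{G_w}$, or if $\lambda$ is degenerate at $w$ and it is the special type with the same $r|_{I_w}$.

The non-degenerate parameters correspond to the infinite-dimensional irreducible representations of $\GL_2(F_w)$. By a representation of type $\tau_w$ we mean one of these whose parameter has type $\tau_w$, or its transfer to $D_w^\times$. Two representations of the same type have isomorphic restrictions to every compact subgroup: either they are unramified twists of each other, or they are induced from characters which agree on the units. We say that $\tau_w$ \emph{fits} $(D_w,U_w)$ if representations of $D_w^\times$ of type $\tau_w$ exist and have non-zero $U_w$-invariants. Then
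\begin{equation}\label{dictionary}
\pi_{D_w}(\rho_\lambda)^{U_w}\neq0\iff\text{some type compatible with $\lambda$ fits }(D_w,U_w).
\end{equation}

We use the same words for tuples $\tau=(\tau_w)_{w\in S^p}$. Let $\cP(\tau)$ be the set of points $\rho_\pi$ of type $\tau$, and let $Z(\tau)$ be its Zariski closure. The Swan conductor of a point at $w\in S^p$ equals that of $\rhobar$, so its conductor is bounded. Hence only finitely many $\cP(\tau)$ are non-empty. A representation is \emph{pro-modular} if it lies in $\bigcup_\tau Z(\tau)$ for some $S$ and $\rhobar$.

The same bound has a second consequence. For $v\in S^p$ there is a compact open normal subgroup $K_v$ of the units of the quaternion division algebra over $F_v$, depending only on $\rhobar|_{G_v}$, which fixes $H_B(U,\OO)_{\rhobar}$ pointwise for every definite $B$ ramified at $v$ and every $U$. Here ramification outside $S$ is allowed.

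\begin{lemma}\label{compatible}
If $\lambda\in Z(\tau)$ then $\tau$ is compatible with $\lambda$. The points which are degenerate at a given $w$ form a closed set, which contains no $\rho_\pi$.
\end{lemma}
\begin{proof}
The trace on $I_w$ is constant on $\cP(\tau)$, hence on $Z(\tau)$. It determines $r|_{I_w}$. If $\tau_w$ is special then $\delta_w$ vanishes on $Z(\tau)$ and $r|_{I_w}$ is scalar, so $\lambda$ has type $\tau_w$ or is degenerate. If $\tau_w$ is not special, there is an open subgroup $I'\subset I_w$ with $\tr(g\sigma)=\tr g$ on $Z(\tau)$, for all $g\in G_F$ and $\sigma\in I'$. Since $\rho_\lambda$ is semisimple it is trivial on $I'$, so $N=0$.

In the same way, degeneracy is expressed by the equations $\delta_w=0$ and $2\tr(g\sigma)=\tr g\tr\sigma$ for $g\in G_F$ and $\sigma\in I_w$. The last assertion holds because $\pi_w$ is infinite-dimensional.
\end{proof}

\subsection{Cayley--Hamilton modules}
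Let $\rho:G_F\to\GL_2(\OO)$ be absolutely irreducible over $E$. An $\OO[G_F]$-module is a \emph{$\rho$-module} if it is killed by $g^2-\tr\rho(g)\,g+\det\rho(g)$ for every $g\in G_F$.

\begin{lemma}\label{CH}
There is an integer $c$, depending only on $\rho$, such that $p^cM_2(\OO)\subset\rho(\OO[G_F])$ and the following hold for every $\rho$-module $V$ and every $a\in\OO[G_F]$.
\begin{enumerate}
\item If $\rho(a)=0$ then $p^caV=0$.
\item If $aV=0$ and $\rho(a)\not\equiv0\bmod p^b$, then $e(V)\leq b+3c$.
\end{enumerate}
\end{lemma}
\begin{proof}
We follow \cite{BLR}. Choose $c'$ with $p^{c'}M_2(\OO)\subset\rho(\OO[G_F])$, and put $c=4c'$. Write $g^*=\det\rho(g)g^{-1}$, and let $A$ be the quotient of $\OO[G_F]$ by the relations $g+g^*=\tr\rho(g)$. Both $\rho$ and the action on $V$ factor through $A$, and $*$ extends to an anti-involution of $A$ with $x+x^*=\tr\rho(x)$. Expanding $x^*x$ and pairing $g^*h$ with $h^*g$ shows that $x^*x$ is a scalar. It therefore equals $\det\rho(x)$.

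Let $x\in A$ with $\rho(x)=0$. For every $y$ we have $xy=-(xy)^*=y^*x$. Applying this to $x(yz)$ and to $(xy)z$ gives $ux=0$, where $u=y^*z^*-z^*y^*$. Hence $\det\rho(u)\,x=0$. Choose $y^*$ and $z^*$ mapping to $p^{c'}$ times the two off-diagonal matrix units. Then $\det\rho(u)=-p^c$, which proves (1).

In (2), the two-sided ideal of $M_2(\OO)$ generated by $\rho(a)$ contains $p^b$. Thus $p^{b+2c}=\rho(\sum y_iaz_i)$ for some $y_i,z_i\in\OO[G_F]$, and we apply (1) to the difference.
\end{proof}

\section{Bad reduction and eigenvectors modulo $p^n$}\label{reduction}
\subsection{Notation}
In this section $\lambda$ is a point which is not very Eisenstein, and $\rho:G_F\to\GL_2(\OO)$ is a lattice in $\rho_\lambda$. Fix $w_0\notin S$ and $c_0$ with $p^{c_0}\in\lambda(\delta_{w_0})\OO$. The letter $q$ denotes a place outside $S\cup\{w_0\}$, at which we now allow ramification. The letter $C$ denotes constants which depend on $\rho$, $S$ and $w_0$, but \emph{not on $n$, $q$, the algebra or the level}.

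Write $[\lambda]$ for the common kernel of the operators $T_w-\lambda(T_w)$ and $S_w-\lambda(S_w)$. Put
\[e_n(D,U^p)=e\big(H_D(U^p,\Lambda_n)[\lambda]\big)\]
when $w$ runs over the places outside $S$, and write $e_n^q(D,U^p)$ when $q$ is omitted as well. At each finite level the Hecke algebra acts through a finite ring. So an eigenvector in $H_D(U^p,\Lambda_n)$ comes from an eigenvector at level $U_pU^p$ for every small enough $U_p$.

Suppose that $D$ is indefinite and $\rho_\lambda$ is irreducible. By \eqref{ES} and Chebotarev's theorem, $H_D(U,\Lambda_n)[\lambda]$ is a $\rho$-module. We need to control what is lost when the level shrinks.

\begin{lemma}\label{shrink}
Let $D$ be indefinite and let $U'\subset U$ be open. Assume that $\rho_\lambda$ is irreducible, or that $U'$ is maximal at $w_0$. Then the kernel of $H_D(U,\Lambda_n)[\lambda]\to H_D(U',\Lambda_n)$ is killed by $p^C$.
\end{lemma}
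\begin{proof}
We may assume that $U'$ is normal in $U$. If $\Delta$ is the covering group, the kernel embeds in $H^1(\Delta,H^0(X_D(U')_{\overline F},\Lambda_n))$. If $U'$ is maximal at $w_0$, this group is killed by $\delta_{w_0}$. In any case $G_F$ acts on it through an abelian quotient, by the reciprocity law for connected components. If $\rho_\lambda$ is irreducible, apply Lemma \ref{CH}(2) to $g-1$, for a fixed commutator $g$ with $\rho(g)\neq1$.
\end{proof}

Suppose that the algebra is split at $q$ and that $U_q=\GL_2(\OO_q)$. Let $\eta=\mathrm{diag}(1,\varpi_q)$ and $U(q)=U\cap\eta U\eta^{-1}$. We have the map $i(f_1,f_2)=f_1+\eta f_2$ from level $U$ to level $U(q)$, and the pair of trace maps $i^\dagger$ in the other direction. They satisfy
\begin{equation}\label{matrix}
i^\dagger i=\begin{pmatrix}\N q+1&T_q\\S_q^{-1}T_q&\N q+1\end{pmatrix}.
\end{equation}

\subsection{Adding and removing a prime}
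The next two propositions use the vanishing cycle sequences of semistable curves, for which we refer to \cite{Raj} and \cite[\S\S2--3]{Ne1}. These sequences commute with the Hecke operators away from $q$ and with change of coefficients.

\begin{proposition}\label{raise}
Let $B$ be definite and split at $q$, with $U_q=\GL_2(\OO_q)$. Let $D$ be a $q$-neighbour of $B$, and put $V^p=U^{p,q}\OO_{D_q}^\times$. Suppose that
\[\lambda(T_q)\equiv(\N q+1)\alpha,\qquad\lambda(S_q)\equiv\alpha^2\pmod{p^n}\]
for some $\alpha\in\OO^\times$. Then $e_n^q(D,V^p)\geq e_n(B,U^p)-\mathrm{ord}_p(\N q-1)-C$.
\end{proposition}
\begin{proof}
Take $U_p$ small, put $V=U_pV^p$, and let $f\in H_B(U,\Lambda_n)[\lambda]$. By \eqref{matrix}, the function $f'=f-\alpha^{-1}\eta f$ lies in $\ker i^\dagger$. If $p^ef'=0$, then $p^ef$ is invariant under $\GL_2(\OO_q)$ and its conjugate by $\eta$, hence under $\SL_2(F_q)$. By strong approximation it factors through $\Nrd$, so it is killed by $\delta_{w_0}$. Thus $e(\OO f')\geq e(\OO f)-c_0$.

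By the \v{C}erednik--Drinfeld uniformisation \cite[Theorem 5.3]{Var}, $X_D(V)$ has a semistable model at $q$ whose geometric special fibre has rational components. Its dual graph $\cG$ has edges $X_B(U(q))$ and vertices $X_B(U)\sqcup X_B(U)$, with incidence given by the two degeneracy maps. For $A=\OO$ or $\Lambda_n$ we get an exact sequence of free $A$-modules
\[0\to H^1(\cG,A)\to H_D(V,A)\to H_1(\cG,A)(-1)\to0,\]
in which $H_1(\cG,A)=\ker i^\dagger\subset H_B(U(q),A)$.

Let $u$ be the automorphism given by a uniformiser of $D_q$. Then $\phi_q$ acts as $u$ on the first term and as $\N q\,u$ on the last. With coefficients in $\Qpb$ this is local--global compatibility for unramified twists of the Steinberg representation, and it follows for $\OO$ and $\Lambda_n$. Therefore $\phi_q-u$ induces a Hecke equivariant map $\ker i^\dagger\to H_D(V,\Lambda_n)$, whose composite with the projection to $\ker i^\dagger$ is $(\N q-1)u$. Apply this map to $f'$, and use Lemma \ref{shrink} to pass to the limit over $U_p$.
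\end{proof}

\begin{proposition}\label{lower}
Let $D$ be indefinite and split at $q$, with $U_q=\GL_2(\OO_q)$. Let $B$ be its $q$-neighbour, and put $V^p=U^{p,q}\OO_{B_q}^\times$. Suppose that $\rho_\lambda$ is irreducible and that $\rho(\phi_q)$ is not scalar modulo $p^b$. Then $e_n^q(D,U^p)\geq e_n^q(B,V^p)-b-C$.
\end{proposition}
\begin{proof}
Take $U_p$ small and put $V=U_pV^p$. The curve $X_D(U(q))$ has a regular semistable model at $q$. Its geometric special fibre consists of two copies of the reduction of $X_D(U)$, crossing at the supersingular points, and these points are indexed by $X_B(V)$. See \cite{Jar} and \cite[\S11]{Ca1}, or \cite{KM,Buz} if $F=\Q$.

Let $H=H_D(U(q),\Lambda_n)$, and let $W\subset H$ be the cohomology of the special fibre. There are exact sequences
\[H_B(V,\Lambda_n)\xrightarrow{\ \beta\ }W\to H_D(U,\Lambda_n)^{\oplus2},\qquad 0\to W\to H\xrightarrow{\ \gamma\ }H_B(V,\Lambda_n).\]
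The kernel of $\beta$ consists of the functions pulled back from the set of connected components, so it is killed by $\delta_{w_0}$. By the Picard--Lefschetz formula and regularity, $\beta\gamma=\sigma-1$ for a suitable $\sigma\in I_q$. As in the previous proof, local--global compatibility shows that $\phi_q$ acts on the image of $\beta$ as the Hecke operator $u=[U(q)\eta U(q)]$, which commutes with $G_F$.

Put $L=H[\lambda]$. Using $\beta$ we find $e(L)\geq e^q_n(B,V^p)-c_0$. Since $\rho(\sigma)=1$, Lemma \ref{CH}(1) gives $\gamma(p^cL)\subset\ker\beta$, and hence $p^{c+c_0}L\subset W$. Let $e=e(H_D(U,\Lambda_n)[\lambda])$. Then the $G_F$-stable module $L'=p^{c+c_0+e}L$ lies in the image of $\beta$. So $L'$ is killed by $\phi_qg-g\phi_q$ for every $g\in\OO[G_F]$. By hypothesis we can choose $g$ such that the image of this element under $\rho$ is non-zero modulo $p^{b+c}$. Lemma \ref{CH}(2) gives $e(L')\leq b+4c$. Hence $e\geq e_n^q(B,V^p)-b-5c-2c_0$, and we conclude by Lemma \ref{shrink}.
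\end{proof}

\subsection{Restriction to the basic locus}\label{uniform}
Let $D$ be indefinite, let $v$ be any finite place, and let $B$ be the $v$-neighbour of $D$. Let $\mathbb{C}_v$ be a completed algebraic closure of $F_v$, and let $U_v\subset\OO_{D_v}^\times$ be a principal congruence subgroup. Write $\cM$ for the Lubin--Tate space (if $D_v$ is split) or the Drinfeld space (if it is not) of level $U_v$ over $\mathbb{C}_v$, with its continuous action of $B_v^\times$. Uniformisation gives maps
\[\Theta_g:\cM\to X_D(U_vU^v)_{\mathbb{C}_v}^{\mathrm{an}},\qquad g\in B^\times\backslash B_f^\times/U^v.\]
They satisfy $\Theta_{gh}=\Theta_g\circ h$ for $h\in B_v^\times$, and they are compatible with the adelic action away from $v$ as $U^v$ varies. For small enough $U^v$ the following hold.

\begin{enumerate}
\item[(a)] If $D_v$ is not split, the $\Theta_g$ are local isomorphisms of Berkovich spaces and their images cover the curve \cite{Var,BZ}.
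\item[(b)] If $D_v$ is split, each geometric component of the curve has a proper flat regular model $\cY$ over $\OO_L$, where $L$ is the composite of the completed maximal unramified extension of $F_v$ with a finite abelian extension of $F_v$. This model is smooth outside the finite set of supersingular points, and every irreducible component of its special fibre contains such a point. The tube of each supersingular point is the isomorphic image of an open subspace of $\cM$ under some $\Theta_g$. See \cite[\S\S7--11]{Ca1}; for $F=\Q$ these are the models with Drinfeld level structure of \cite{KM} and their quaternionic analogues.
\end{enumerate}

We also use Berkovich's continuity theorem \cite[\S7]{Ber} (see also \cite[\S2]{Sch}): given an affinoid $Y\subset\cM$ and a class in $H^1_{\text{\'et}}(Y,\Lambda_n)$, some open subgroup of $B_v^\times$ preserves $Y$ and fixes the class.

\begin{lemma}\label{kernel}
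Let $U^v$ be small enough for (a) or (b) to hold, and let $x\in H_D(U_vU^v,\Lambda_n)$. If $\Theta_g^*x$ vanishes on every affinoid of $\cM$, for every $g$, then $x$ is fixed by the commutator subgroup of $G_v$.
\end{lemma}
\begin{proof}
Regard $x$ as a $\Lambda_n$-torsor. In case (a) it is locally trivial on the underlying topological space of the Berkovich curve. So it comes from $H^1(\cG,\Z)\otimes\Lambda_n$, where $\cG$ is the dual graph of the semistable reduction. Take a prime $\ell$ which is invertible at $v$. Then $H^1(\cG,\overline{\Q}_\ell)$ is the image of the monodromy operator on the $\ell$-adic cohomology of the curve. That cohomology is a direct sum of two-dimensional representations, so this image is a direct sum of characters of $G_v$. Hence $G_v$ acts on $H^1(\cG,\Z)$ through an abelian quotient.

In case (b) we work on one geometric component. Choose a finite extension $L'/L$ over which the torsor is defined. The scheme $\cY'=\cY\otimes\OO_{L'}$ is Cohen--Macaulay and regular in codimension one, hence normal. Let $\cZ$ be its normalisation in the torsor, so that $\cY'=\cZ/\Lambda_n$. By the reduced fibre theorem we may enlarge $L'$ so that $\cZ$ has reduced special fibre. The tube over $\mathbb{C}_v$ of each closed point of $\cZ$ is then connected \cite{Bos}.

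The tube of a supersingular point $y$ is an increasing union of affinoids. On each of these the torsor has a finite non-empty set of sections, so it is trivial on the whole tube. If $z\in\cZ$ lies above $y$, the tube of $z$ lies in a single sheet of this trivial torsor. Therefore $z$ has trivial stabiliser in $\Lambda_n$, and $\cZ\to\cY'$ is \'etale above $y$.

It follows that $\cZ\to\cY'$ is \'etale above every generic point of the special fibre. By purity of the branch locus it is \'etale above the smooth points too, hence everywhere. So $x$ comes from $H^1(\cY',\Lambda_n)$. By proper base change this group equals $H^1(\cY,\Lambda_n)$, since the two schemes have the same special fibre. Thus $x$ is defined over $L$, and the lemma follows.
\end{proof}

\begin{proposition}\label{switch}
Suppose that $\rho_\lambda$ is irreducible, and let $v\in S$ be such that $\rho(G_v)$ is non-abelian. Let $D$ be indefinite, with $v$-neighbour $B$. If $v\mid p$, put $V^p=U^p$. If $v\nmid p$, assume that $D_v$ is split and put $V^p=K_vU^{p,v}$, with $K_v$ as in \S\ref{types}. Then
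\[e_n(B,V^p)\geq e_n(D,U^p)-C.\]
The same holds for $e_n^q$, and then $D$ may ramify at $q$.
\end{proposition}
\begin{proof}
By Lemma \ref{shrink} there is a level $U$, with $U_v$ a principal congruence subgroup and with the given factors away from $p$ and $v$, such that $H=H_D(U,\Lambda_n)[\lambda]$ has $e(H)\geq e_n(D,U^p)-C$. Given $x\in H$, an affinoid $Y\subset\cM$ and a linear map $\ell:H^1_{\text{\'et}}(Y,\Lambda_n)\to\Lambda_n$, consider the function
\[g\mapsto\ell(\Theta_g^*x|_Y)\]
on $B^\times\backslash B_f^\times/U^v$. It is locally constant by the continuity theorem, and it has eigenvalues $\lambda$. If $v\nmid p$ it is therefore fixed by $K_v$. So it lies in $H_B(V^p,\Lambda_n)[\lambda]$, and is killed by $p^e$, where $e=e_n(B,V^p)$.

Since $\Lambda_n$ is self-injective, the maps $\ell$ separate classes. Hence every $x\in p^eH$ satisfies the vanishing hypothesis of Lemma \ref{kernel}. Let $H'$ be the image of $p^eH$ at a level where $U^v$ is small enough for that lemma. Fix a commutator $\sigma$ in $G_v$ with $\rho(\sigma)\neq1$. Then $\sigma-1$ kills the $\rho$-module $H'$, so $e(H')\leq C$ by Lemma \ref{CH}(2). Lemma \ref{shrink} now gives $e(p^eH)\leq C$. The proof for $e_n^q$ is the same.
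\end{proof}

\section{Eigenvectors in completed cohomology}
\subsection{Approximation}
Let $\Pi\subset\Ht_D(U^p)$ be a closed saturated submodule, stable under $D_p^\times$ and the Hecke operators.

\begin{lemma}\label{approx}
Suppose that $\lambda$ does not occur in $\Pi$. Then there are a finite set $\Sigma$ of places outside $S$ and an integer $N$ such that, for every $n$, the common kernel on $\Pi/p^n$ of $T_w-\lambda(T_w)$ and $S_w-\lambda(S_w)$, for $w\in\Sigma$, is killed by $p^N$.
\end{lemma}
\begin{proof}
The dual $M=\Hom_\OO(\Pi,\OO)$ is finitely generated over the Noetherian ring $\OO[[U_p]]$. The submodule $M'$ generated by the images of all $T_w-\lambda(T_w)$ and $S_w-\lambda(S_w)$ is therefore closed, and is already generated by those with $w$ in a finite set $\Sigma$. The $\OO$-torsion of $M/M'$ is likewise closed and killed by some $p^N$. The torsion free quotient is compact, hence a product of copies of $\OO$. It is zero because $\Hom_{\mathrm{cts}}(M/M',\OO)=\Pi[\lambda]=0$. The kernel in the statement is $\Hom_{\mathrm{cts}}(M/M',\Lambda_n)$.
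\end{proof}

In particular $\lambda$ occurs in $\Ht_D(U^p)$ as soon as $e(H_D(U^p,\Lambda_n)[\lambda])$ is unbounded. Conversely, if $\lambda$ occurs then this exponent is $n$ for every $n$.

\begin{corollary}\label{closed}
Let $Z$ be a closed set of points and $Z^0\subset Z$ a dense open subset. If every point of $Z^0$ occurs in $\Pi$, then so does every point of $Z$.
\end{corollary}
\begin{proof}
Let $A$ be the reduced $\OO$-flat quotient of $R$ defining $Z$. Choose a non-zero-divisor $t\in A$ which vanishes on $Z\setminus Z^0$. Given $\lambda\in Z$ and $n$, the points of $Z$ congruent to $\lambda$ modulo $p^n$ form a non-empty affinoid open subset of the rigid generic fibre of $\mathrm{Spf}\,A$. Its ring is flat over $A$, so $t$ is not nilpotent there. Hence this affinoid contains some $\lambda'\in Z^0$, with values in a finite extension $\OO'$ of $\OO$.

A primitive eigenvector for $\lambda'$ gives an element of $(\Pi/p^n)[\lambda]\otimes_\OO\OO'$ which is not killed by $p^{n-1}$. Since $n$ is arbitrary, Lemma \ref{approx} shows that $\lambda$ occurs.
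\end{proof}

\subsection{Hilbert modular forms and supersingular points}\label{hilbert}
We recall the algebraic theory of Hilbert modular forms from \cite{Rap,DR,DP}. Let $\mathfrak d$ be the different of $F$. Consider abelian schemes $A$ of dimension $[F:\Q]$ with an action of $\OO_F$, whose Lie algebra is locally free of rank one over the tensor product of $\OO_F$ with the base ring. A level $N$ structure is an $\OO_F$-linear closed immersion $j:\mathfrak d^{-1}\otimes\mu_N\to A$.

For $N\geq4$ and a fractional ideal $\mathfrak c$, the $\mathfrak c$-polarised pairs $(A,j)$ are parametrised by a smooth scheme $\cX_{\mathfrak c}(N)$ over $\Z$. All its fibres are geometrically irreducible, including those at primes dividing $N$. The forgetful map $\cX_{\mathfrak c}(Np^m)\to\cX_{\mathfrak c}(N)$ is \'etale, and is finite after inverting $p$. Polarisations extend uniquely to deformations of $A$ with its $\OO_F$-action.

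Put $\omega_A=\det(\mathrm{Lie}\,A)^\vee$. A form of weight two and level $N$ over $\OO$ assigns to each $(A,j)$ over an $\OO$-algebra a section $f(A,j)$ of $\omega_A^{\otimes2}$, compatibly with base change. For $w\nmid Np$ we have
\begin{equation}\label{hecke}
\N w\,(T_wf)(A,j)=\sum_Hf(A/H,j),\qquad\N w^2\,(S_wf)(A,j)=f(A/A[w],j).
\end{equation}
Here $H$ runs over the $\OO_F$-stable subgroups of $A[w]$ of order $\N w$, and level structures and differentials are transported by the quotient maps.

The expansions of $f$ at the standard cusps have coefficients $a(\mathfrak m,f)$, indexed by the non-zero ideals of $\OO_F$, together with constant terms. By the $q$-expansion principle, a classical form with all these coefficients in $\OO$ is defined over $\OO$. It is non-zero modulo $\varpi$ if one of them is a unit.

Let $\cP$ consist of the points $\rho_\pi$ together with the points $\psi_1\oplus\psi_2\epsilon^{-1}$, where the $\psi_i$ have finite order and $\psi_1\psi_2$ is totally even. The latter come from Eisenstein series of weight two \cite{Shi}. Enlarge $S$ so that it is the set of places above a set of at least two rational primes. For each $\mu\in\cP$, removing the Euler factors at $S$ gives a classical eigenform $f_\mu$ such that $a(\mathfrak m,f_\mu)=\mu(T_{\mathfrak m})$ for $\mathfrak m$ prime to $S$, and all other coefficients vanish. (This includes the series $E_2$ over $\Q$, which becomes holomorphic.) Since tame conductors are bounded, $f_\mu$ has level $N_0p^m$ for some $m$, where $N_0\geq4$ is prime to $p$, supported in $S$, and independent of $\mu$.

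Let $B_0$ be the base change to $F$ of the quaternion algebra over $\Q$ ramified at $p$ and $\infty$. It is definite, and split at every finite place prime to $p$. Let $U(N_0)$ be the principal congruence tame level.

\begin{proposition}\label{seed}
Every point $\lambda$ in the closure of $\cP$ occurs in $\Ht_{B_0}(U(N_0))$.
\end{proposition}
\begin{proof}
Fix $n$. By Lemma \ref{approx} it suffices to find an eigenvector modulo $p^n$ which is not killed by $p^{n-1}$.

\emph{Step 1: a Hilbert eigenform modulo $p^n$.} For a finite Galois stable subset $J\subset\cP$, let $\T_J$ be the image of $R$ in $\prod_J\Qpb$. It is finite and free over $\OO$. The kernels of the maps $R\to\T_J$ have intersection contained in $\ker\lambda$. By compactness, $\lambda\bmod p^n$ factors through some $\T_J$.

Every linear map $\varphi:\T_J\to\OO$ is a combination $\sum_{\mu\in J}c_\mu\mu$. The form $f_\varphi=\sum c_\mu f_\mu$ has coefficients $\varphi(T_{\mathfrak m})$ or $0$, so it is defined over $\OO$. The map $\varphi\mapsto f_\varphi$ is Hecke equivariant. Take $\varphi$ lifting $\lambda\bmod p^n$. We obtain a form $f$ over $\OO$, of some level $N_0p^m$, which is non-zero modulo $\varpi$ and has eigenvalues $\lambda$ modulo $p^n$.

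\emph{Step 2: restriction to an isogeny class.} Choose a supersingular elliptic curve $E_0$ over a finite field $k$ of characteristic $p$, whose Frobenius is an integer congruent to $1$ modulo $N_0$. Put $A_0=E_0\otimes_\Z\OO_F$, and fix a level $N_0$ structure on it. Then $\End^0_F(A_0)=B_0$. The group $K=\mathrm{Aut}_{\OO_F}(A_0[p^\infty])$ is compact open in $B_{0,p}^\times$. Put $G=K\times(B_{0,f}^p)^\times$ and $\Gamma=B_0^\times\cap G$. By weak approximation, $\Gamma\backslash G=B_0^\times\backslash B_{0,f}^\times$.

Let $\cR$ be the universal deformation ring over $W(k)$ of $A_0[p^\infty]$ with its $\OO_F$-action. Let $\cI\to\Spec\cR$ be the scheme of level $p^m$ structures on the universal $p$-divisible group. Put
\[W=H^0(\cI,\omega^{\otimes2})\otimes_{\Z_p}\OO.\]
The group $K$ acts compatibly on $\cR$, $\cI$ and $W$.

For $g\in G$, let $A_g/k$ be the abelian variety which is prime-to-$p$ quasi-isogenous to $A_0$ and has prime-to-$p$ Tate module $g^pT^pA_0$. We use $g^p$ to give it a level $N_0$ structure, and $g_p$ to identify $A_0[p^\infty]$ with $A_g[p^\infty]$. Up to isomorphism these data depend only on $\Gamma gU(N_0)$. By the Serre--Tate theorem they identify $\cR$ with the completed local ring of $\cX_{\mathfrak c}(N_0)_{W(k)}$ at $A_g$, where $\mathfrak c$ is the polarisation class of $A_g$. They also identify $\cI$ with the pullback of $\cX_{\mathfrak c}(N_0p^m)$. In particular $W$ is flat over $\OO$. Evaluating $f$ on the resulting family over $\cI$ gives an element $\Phi(g)\in W$. We have
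\[\Phi(\gamma ghu)=h^{-1}\Phi(g)\qquad(\gamma\in\Gamma,\ h\in K,\ u\in U(N_0)).\]

The quotients in \eqref{hecke} correspond to larger Tate modules. Let $T'_w$ and $S_w'$ be the Hecke operators of $\mathrm{diag}(\varpi_w^{-1},1)$ and $\varpi_w^{-1}$. Then \eqref{hecke} gives
\begin{equation}\label{twisted}
T'_w\Phi\equiv\N w\,\lambda(T_w)\Phi,\qquad S'_w\Phi\equiv\N w^2\lambda(S_w)\Phi\pmod{p^nW}.
\end{equation}

Choose $\mathfrak c$ such that $f$ is non-zero on the special fibre of $\cX_{\mathfrak c}(N_0p^m)$. Since $\Nrd g^p$ runs through all narrow ideal classes, some $A_{g_0}$ has polarisation class $\mathfrak c$. The map from $\cI$ to $\cX_{\mathfrak c}(N_0p^m)$ given by $g_0$ is flat. The special fibre of $\cI$ is non-empty, because the images of both $\Spec\cR$ and $\cX_{\mathfrak c}(N_0p^m)$ contain the generic point of the special fibre of $\cX_{\mathfrak c}(N_0)$. A non-zero section of a line bundle on an integral scheme stays non-zero under a flat pullback to a non-empty scheme. Hence $\Phi(g_0)\notin\varpi W$, and so $p^{n-1}\Phi(g_0)\notin p^nW$.

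\emph{Step 3: a locally constant function.} The integral closure $\cR_m$ of $\cR$ in $\cI[1/p]$ is finite over $\cR$. Put $W_0=(\omega^{\otimes2}\otimes_\cR\cR_m)\otimes_{\Z_p}\OO$. Then $W\subset W_0[1/p]$, so $W$ is the union of the $K$-stable finite $\cR$-modules $W\cap p^{-a}W_0$. The set $\Gamma\backslash G/KU(N_0)$ is finite, so $\Phi$ has values in one of these. Let $W'$ be its image in $W/p^n$.

By Krull's intersection theorem, $p^{n-1}\Phi(g_0)$ is non-zero in $W''=W'/\mathfrak m_\cR^sW'$ for some $s$. This is a finite module. Every subgroup of finite index in the compact $p$-adic Lie group $K$ is open, so $K$ acts smoothly on $W''$. Choose a linear map $W''\to\Lambda_n$ which does not kill $p^{n-1}\Phi(g_0)$. Composing it with $\Phi$ gives $\Phi'\in H_{B_0}(U(N_0),\Lambda_n)$, which satisfies \eqref{twisted} and has $p^{n-1}\Phi'\neq0$.

Finally, let $\nu:B_0^\times\backslash B_{0,f}^\times\to\Z_p^\times$ be the continuous character
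\[\nu(g)=|\Nrd g|_f\,N_{F_p/\Q_p}(\Nrd g_p).\]
The automorphism $g\mapsto g/\Nrd g$ exchanges $T_w,S_w$ with $T'_w,S'_w$. So the function $g\mapsto\nu(g)\Phi'(g/\Nrd g)$ is the required eigenvector.
\end{proof}

\subsection{Forms which are supercuspidal above $p$}
To apply Proposition \ref{switch} at the places above $p$, we need enough points which are irreducible there.

\begin{lemma}\label{sc}
Let $B$ be definite. Every $f\in H_B(U^p,\Lambda_n)$ lifts to an element of $H_B(U^p,\OO)$ lying in the sum of those $\pi^B$ for which $\pi_v$ is supercuspidal at every $v\mid p$.
\end{lemma}
\begin{proof}
For $v\mid p$ fix a maximal order $\OO_{B_v}$, and an element $\beta_v\in\OO_{B_v}$ of trace zero which generates a quadratic field extension of $F_v$. For $a\geq m+2$ define a homomorphism
\[\theta_v:J_v=1+p^a\OO_{B_v}\to\Z/p^m,\qquad1+p^ax\mapsto\mathrm{Tr}_{F_v/\Q_p}\Trd(\beta_vx).\]
It is trivial on the centre of $B_v^\times$ intersected with $J_v$.

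There is an integer $b$, independent of $a$, $m$ and $v$, such that $\theta_v(J_v\cap N)$ contains $p^b\Z/p^m$ for each of the following groups $N$. If $B_v$ is split, $N$ is the unipotent radical of any Borel subgroup. Here we use that $\Trd(\beta_vx)$ does not vanish on the compact set of primitive nilpotent matrices $x$, because $\beta_v$ has no eigenline. If $B_v$ is not split, $N=\ker\Nrd$. Here we use the elements $\exp(p^ax)$ with $x\in\OO_v\beta_v$.

Let $\xi$ be a character of $\Z/p^m$ which is non-trivial on $p^b\Z/p^m$. By Mackey's formula, $\xi\circ\theta_v$ occurs in no principal series in the split case. It occurs in no character of $B_v^\times$ in the non-split case. So any irreducible representation containing it is supercuspidal, or is the transfer of a supercuspidal representation.

Take $m=n+b$, and take $a$ so large that $J=\prod_{v\mid p}J_v$ fixes $f$. Define $\varphi:\Z/p^m\to\Z$ to be $1-p^n$ on $\{0,\dots,p^b-1\}$ and $1$ elsewhere. It sums to zero over every coset of $p^b\Z/p^m$, so it is a linear combination of characters $\xi$ as above.

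The stabilisers for the action of $J$ on $B^\times\backslash B_f^\times/U^p$ are central. Indeed, if $\gamma\in B^\times$ gives an element of a stabiliser, then $\gamma/\overline\gamma$ is a root of unity which is conjugate into $J$, and so equals $1$. Choose representatives $y_j$ for the finitely many orbits. Then
\[y_jh\mapsto\tilde f_j\prod_{v\mid p}\varphi(\theta_v(h_v))\qquad(h\in J),\]
where $\tilde f_j\in\OO$ lifts $f(y_j)$, is well defined. It is a lift of the required kind.
\end{proof}

Let $\T_D(U^p)$ be the quotient of $R$ which acts faithfully on $H_D(U^p,\OO)_{\rhobar}$. This is the factor at $\rhobar$ of the big Hecke algebra. Call a point $\lambda$ \emph{good} if $\rho_\lambda|_{G_v}$ is irreducible for every $v\mid p$, and $\lambda$ is non-degenerate at every $w\in S^p$.

\begin{corollary}\label{good}\leavevmode
\begin{enumerate}
\item The set of points of $\T_D(U^p)$ is the union of the $Z(\tau)$ for which $\tau$ fits $(D,U^p)$. Every point occurring in $\Ht_D(U^p)$ lies in this set.
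\item The good points form a dense open subset of each $Z(\tau)$.
\end{enumerate}
\end{corollary}
\begin{proof}
For indefinite $D$, (1) follows from the decomposition of $H_D(U,\Qpb)$ and the density of $H_D(U^p,\OO)$. For definite $D$ we also use Lemma \ref{sc}, which shows that an element of $R$ killing the cusp forms kills everything.

In (2), openness follows from Lemma \ref{compatible} and the openness of irreducibility. Let $\cP^{\mathrm{sc}}(\tau)\subset\cP(\tau)$ consist of the $\rho_\pi$ with $\pi$ supercuspidal at every place above $p$. These points are good, by local--global compatibility. By Proposition \ref{seed} and Lemma \ref{sc}, each point of $\cP(\tau)$ lies in the closure of one of the finitely many sets $\cP^{\mathrm{sc}}(\tau')$. Lemma \ref{compatible} forces $\tau'=\tau$. So $\cP^{\mathrm{sc}}(\tau)$ is dense in $Z(\tau)$.
\end{proof}

\subsection{Changing the quaternion algebra}
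Say that $\lambda$ \emph{occurs for $D$} if it occurs in $\Ht_D(U^p)$ for some $U^p$ which is maximal outside $S$.

\begin{proposition}\label{neighbour}
Let $\rho=\rho_\lambda$ be irreducible and totally odd, and let $v\in S$ be such that $\rho(G_v)$ is non-abelian. Let $D$ and $D'$ be $v$-neighbours, with $D_v$ split if $v\nmid p$. If $\lambda$ occurs for $D$, then it occurs for $D'$.
\end{proposition}
\begin{proof}
Suppose that $\lambda$ occurs in $\Ht_D(U^p)$, so that $e_n(D,U^p)=n$. Define $V^p$ as in Proposition \ref{switch}. If $D$ is indefinite, that proposition and Lemma \ref{approx} show that $\lambda$ occurs in $\Ht_{D'}(V^p)$.

Now let $D$ be definite, and suppose that $\lambda$ does not occur in $\Ht_{D'}(V^p)$. Take $\Sigma$ and $N$ from Lemma \ref{approx}. For $n\geq2$, choose $q\notin S\cup\Sigma\cup\{w_0\}$ whose Frobenius is a complex conjugation in the field cut out by $\rho$ and $\epsilon$ modulo $p^n$. Then
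\[\N q\equiv-1,\qquad\lambda(T_q)\equiv0,\qquad\lambda(S_q)\equiv1\pmod{p^n}.\]
So Proposition \ref{raise} applies with $\alpha=1$, and $\mathrm{ord}_p(\N q-1)\leq1$. Also $\rho(\phi_q)$ is not scalar modulo $p^2$.

Let $D_1$ be a $q$-neighbour of $D$, and let $D_2$ be the $v$-neighbour of $D_1$. Then $D_2$ is the $q$-neighbour of $D'$. Let $U_1^p$ and $V_2^p$ be the tame levels for $D_1$ and $D_2$ which are maximal at $q$ and agree elsewhere with $U^p$ and $V^p$ respectively. Propositions \ref{raise}, \ref{switch} and \ref{lower} give in turn
\[e_n^q(D_1,U_1^p)\geq n-C_1,\qquad e_n^q(D_2,V_2^p)\geq n-C_2,\qquad e_n^q(D',V^p)\geq n-C_3,\]
with constants independent of $n$ and $q$. But $e_n^q(D',V^p)\leq N$, because $q\notin\Sigma$. This is a contradiction for large $n$.
\end{proof}

\section{Tame levels and the Jacquet--Langlands correspondence}
\subsection{Eigenvectors of a given type}
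Let $\Ht_D(U^p)^\tau$ be the $p$-adic completion of the submodule of $H_D(U^p,\OO)$ formed by the classes lying in the sum of the $\pi$-components with $\rho_\pi\in\cP(\tau)$. That submodule is saturated, so $\Ht_D(U^p)^\tau$ is a closed saturated submodule of $\Ht_D(U^p)$. It is stable under $D_p^\times$ and the Hecke operators.

\begin{theorem}\label{occurs}
Suppose that $\tau$ fits $(D,U^p)$. Then a point occurs in $\Ht_D(U^p)^\tau$ if and only if it lies in $Z(\tau)$.
\end{theorem}
\begin{proof}
The ideal of $Z(\tau)$ kills $\Ht_D(U^p)^\tau$, which gives one implication. For the other, Corollaries \ref{closed} and \ref{good}(2) allow us to assume that $\lambda\in Z(\tau)$ is good. Then $\lambda$ has type $\tau$, and $\rho_\lambda$ is irreducible. It is also totally odd, since this is a closed condition.

\emph{Step 1: $\lambda$ occurs for $D$.} It occurs for $B_0$ by Proposition \ref{seed}. We pass from $B_0$ to $D$ through a chain of neighbours. First we add, one at a time, the places $v\nmid p$ where $D$ ramifies. At such a place $\tau_v$ fits a division algebra, so $\rho_\lambda|_{G_v}$ is irreducible or has $N\neq0$. In both cases its image is non-abelian. Then we change the invariants above $p$, where $\rho_\lambda$ is irreducible. If $D$ is indefinite, we choose the split real place at the last step to be that of $D$. Proposition \ref{neighbour} applies at every step.

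\emph{Step 2: the eigenvectors have type $\tau$.} By Lemma \ref{compatible}, $\lambda$ lies in no $Z(\tau')$ with $\tau'\neq\tau$. Choose $t\in\delta_{w_0}R$ which vanishes on all these sets and has $\lambda(t)\neq0$. For every tame level $V^p$, the operator $t$ maps $\Ht_D(V^p)_{\rhobar}$ into $\Ht_D(V^p)^\tau$, since it does so on classical forms. Hence $\Ht_D(V^p)[\lambda]\subset\Ht_D(V^p)^\tau$.

\emph{Step 3: the level.} Suppose that $\lambda$ occurs at level $V^p$, and let $w\in S^p$. It suffices to show that we may replace $V_w$ by $U_w$. The space
\[\Omega=\varinjlim_{V'_w}\Ht_D(V_w'V^{p,w})[\lambda]\otimes_\OO\Qpb\]
is a non-zero smooth representation of $D_w^\times$. The trace maps show that its $V'_w$-invariants are the term indexed by $V'_w$. Let $\sigma$ be an irreducible subquotient. We claim that $\sigma$ has type $\tau_w$. This gives $\sigma^{U_w}\neq0$, and hence $\Omega^{U_w}\neq0$.

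By Step 2 and continuity, an identity between elements of $R$ and of the Hecke algebra of $D_w^\times$ holds on $\Omega$ if it holds on all classical forms of type $\tau$. So $\sigma$ lies in the Bernstein component of the representations of type $\tau_w$. Moreover, every irreducible representation of a maximal compact subgroup which appears in $\sigma$ appears in those representations.

If $D_w$ is not split, or if $\tau_w$ is not scalar on inertia, then every irreducible representation in this component has type $\tau_w$. Otherwise the component is the twist of the unramified one by some $\chi\circ\det$, and there are two cases. If $\tau_w$ is special, then $\sigma|_{\GL_2(\OO_w)}$ does not contain $\chi\circ\det$, so $\sigma$ is a twist of the Steinberg representation. If $\tau_w$ is not special, consider the element of the Bernstein centre given on this component by the formula defining $\delta_w$. It acts as $\delta_w$ on classical forms of type $\tau$, hence as $\lambda(\delta_w)\neq0$ on $\sigma$. It vanishes on the reducible principal series, so $\sigma$ is an irreducible principal series. This proves the claim.
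\end{proof}

\subsection{Changing the type}
It remains to decide which sets $Z(\tau)$ contain a given point.

\begin{theorem}\label{local}
A pro-modular point $\lambda$ lies in $Z(\tau)$ if and only if $\tau$ is compatible with $\lambda$.
\end{theorem}
\begin{proof}
One implication is Lemma \ref{compatible}. For the other, enlarge $S$ so that $\lambda$ lies in at least one $Z(\tau)$. Two compatible types can differ only at places of $S^p$ where $\lambda$ is degenerate. At each such place there are two choices, one of them special.

For a compatible $\tau$, call a pair $(B,U^p)$ \emph{adapted to $\tau$} if the following hold:
\begin{itemize}
\item $B$ is definite, and $\tau$ fits $(B,U^p)$;
\item away from $p$, the algebra $B$ ramifies exactly at the degenerate places of $S^p$ where $\tau_w$ is special;
\item $U_w\supset\SL_2(\OO_w)$ at the other degenerate places of $S^p$.
\end{itemize}
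Such pairs exist, because a place above $p$ can be used to correct the parity. The only compatible type which fits an adapted pair is $\tau$. By Corollary \ref{good}(1) and Theorem \ref{occurs}, $\lambda$ occurs in $\Ht_B(U^p)$ if and only if $\lambda\in Z(\tau)$.

If $\rho_\lambda=\chi\oplus\chi\epsilon^{-1}$ is very Eisenstein, choose an adapted pair with $U^p$ in the kernel of $\chi\circ\Nrd$. This character is an eigenvector in $\Ht_B(U^p)$, so $\lambda\in Z(\tau)$. From now on assume that $\lambda$ is not very Eisenstein.

Let $\tau$ and $\tau'$ be compatible types which differ at just one place $q$, with $\tau'_q$ special. We prove two implications:
\begin{enumerate}
\item[(i)] if $\lambda\in Z(\tau)$, then $\lambda\in Z(\tau')$;
\item[(ii)] if $\lambda\in Z(\tau')$ and $\rho_\lambda$ is irreducible, then $\lambda\in Z(\tau)$.
\end{enumerate}
Both are unaffected by twisting by a Hecke character of finite order and enlarging $S$. Every smooth character of $\OO_q^\times$ is the restriction of such a character, so we may assume that $\rho_\lambda$ is unramified at $q$. The eigenvalues of $\rho_\lambda(\phi_q)$ are then $\alpha$ and $\N q\,\alpha$ for some unit $\alpha$. We apply \S\ref{reduction} with $S\setminus\{q\}$ in place of $S$.

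For (i), take $(B,U^p)$ adapted to $\tau$, with $U_q=\GL_2(\OO_q)$. Then $e_n(B,U^p)=n$ for all $n$. By Proposition \ref{raise} and Lemma \ref{approx}, $\lambda$ occurs for a $q$-neighbour $D$ of $B$ at level $U^{p,q}\OO_{D_q}^\times$. The only compatible type which fits this pair is $\tau'$, so $\lambda\in Z(\tau')$ by Corollary \ref{good}(1).

For (ii), take $(B,U^p)$ adapted to $\tau'$, with $U_q=\OO_{B_q}^\times$. The matrix $\rho_\lambda(\phi_q)$ is not scalar. By Proposition \ref{lower} and Lemma \ref{approx}, $\lambda$ occurs for a $q$-neighbour of $B$ at level $U^{p,q}\GL_2(\OO_q)$. The only compatible type which fits this pair is $\tau$, so $\lambda\in Z(\tau)$.

This proves the theorem when $\rho_\lambda$ is irreducible. Let $\rho_\lambda=\chi_1\oplus\chi_2$, and let $\tau^0$ be its type, which is nowhere special. By (i) it suffices to show that $\lambda\in Z(\tau^0)$.

We first check that every totally odd reducible point $\chi_1'\oplus\chi_2'$ lies in the closure of $\cP$. The pair $(\chi_1',\chi_2'\epsilon)$ is a character of the quotient $\Delta$ of $G_{F,S}^{\mathrm{ab}}\times G_{F,S}^{\mathrm{ab}}$ by the diagonally embedded complex conjugations. The characters of $\Delta$ of finite order give Eisenstein series of weight two, and they separate the elements of $\OO[[\Delta]]$. This proves the assertion. By Proposition \ref{seed} and Corollary \ref{good}(1), every such point lies in some $Z(\tau)$.

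Apply this to the points $\lambda_j$ given by $\chi_1\epsilon^{2(p-1)p^j}\oplus\chi_2$. They have type $\tau^0$, and for large $j$ they are non-degenerate at every place of $S^p$. So $\lambda_j\in Z(\tau^0)$ for large $j$, by Lemma \ref{compatible}. They converge to $\lambda$, and hence $\lambda\in Z(\tau^0)$.
\end{proof}

\subsection{Proofs of the main theorems}
In each proof we take $S$ large enough for all the data involved.

\begin{proof}[Proof of Theorem \ref{A}]
By Corollary \ref{good}(1) and Theorem \ref{occurs}, $\rho$ occurs in $\Ht_D(U^p)$ if and only if it lies in $Z(\tau)$ for some $\tau$ which fits $(D,U^p)$. By Theorem \ref{local}, this holds if and only if some compatible type fits $(D,U^p)$. Now use \eqref{dictionary}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Suppose that $\lambda$ occurs in $\Ht_{D'}(V^p)$. Then $\lambda\in Z(\tau)$ for some $\tau$ fitting $(D',V^p)$, and $\tau_q$ is the type of the Steinberg representation for each $q\in Q$. This $\tau$ fits $(D,U^p)$, and the trace maps at $Q$ kill $\Ht_D(U^p)^\tau$. By Theorem \ref{occurs}, $\lambda$ occurs in the new subspace.

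Conversely, suppose that $\lambda$ occurs in the new subspace. Then $\lambda\in Z(\tau)$ for some $\tau$ fitting $(D,U^p)$. In particular $\rho_\lambda(I_q)$ is unipotent for $q\in Q$. Let $P$ be $-\N q\,S_q$ times the adjugate of the matrix \eqref{matrix}, so that $Pi^\dagger i=\delta_q$. The identity $\delta_q=iPi^\dagger$ holds on classical forms in the image of $i$. It also holds on classical forms which are special at $q$, where both sides vanish. By density it holds on $\Ht_D(U^p)_{\rhobar}$, and so $\lambda(\delta_q)=0$.

Thus the type of the Steinberg representation is compatible with $\lambda$ at every $q\in Q$. Replacing each $\tau_q$ by it gives a compatible type which fits $(D',V^p)$. We conclude by Theorems \ref{local} and \ref{occurs}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Here $\T=\T_D(U^p)$ and $M=\Hom_\OO(\Ht_D(U^p)_{\rhobar},\OO)$. The first assertion follows from Corollary \ref{good}(1) and Theorem \ref{occurs}.

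Suppose that $x\in\T$ is not integral over $I$. On the blow-up of $\Spec\T$ along $(I,x)$, the locus where $I$ does not generate the exceptional ideal is closed and non-empty. By properness it contains a closed point above the maximal ideal of $\T$. The completed local ring $A$ at this point is $\OO$-flat with finite residue field, $x$ is a non-zero-divisor in $A$, and $IA\subset x\mathfrak m_A$.

Since $A[1/p]$ is Jacobson, there is a local homomorphism from $A$ to the integers $\OO'$ of a finite extension of $E$ which does not kill $x$. Its restriction $\lambda$ to $\T$ satisfies $\lambda(x)\notin\lambda(I)\OO'$. A primitive eigenvector for $\lambda$ gives a surjection $M\otimes_\OO\OO'\to\OO'$, where $\T$ acts on the target through $\lambda$. Hence $xM\not\subset IM$. The last assertion is the case $I=(p)$.
\end{proof}

\begin{thebibliography}{BHHMS}
\bibitem[Ber]{Ber} V. Berkovich, \emph{Vanishing cycles for formal schemes}, Invent. Math. 115 (1994).
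\bibitem[Bir]{Bir} C. Birkbeck, \emph{The Jacquet--Langlands correspondence for overconvergent Hilbert modular forms}, arXiv:1610.09711.
\bibitem[Bos]{Bos} S. Bosch, \emph{Eine bemerkenswerte Eigenschaft der formellen Fasern affinoider R\"aume}, Math. Ann. 229 (1977).
\bibitem[BLR]{BLR} N. Boston, H. Lenstra and K. Ribet, \emph{Quotients of group rings arising from two-dimensional representations}, C. R. Acad. Sci. Paris 312 (1991).
\bibitem[BZ]{BZ} J.-F. Boutot and T. Zink, \emph{The $p$-adic uniformization of Shimura curves}, preprint, 1995.
\bibitem[BHHMS]{BHHMS} C. Breuil, F. Herzig, Y. Hu, S. Morra and B. Schraen, \emph{Gelfand--Kirillov dimension and mod $p$ cohomology for $\GL_2$}, Invent. Math. 234 (2023).
\bibitem[Buz]{Buz} K. Buzzard, \emph{Integral models of certain Shimura curves}, Duke Math. J. 87 (1997).
\bibitem[Ca1]{Ca1} H. Carayol, \emph{Sur la mauvaise r\'eduction des courbes de Shimura}, Compositio Math. 59 (1986).
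\bibitem[Ca2]{Ca2} H. Carayol, \emph{Sur les repr\'esentations $l$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ec. Norm. Sup. 19 (1986).
\bibitem[Ch1]{Ch1} G. Chenevier, \emph{Une correspondance de Jacquet--Langlands $p$-adique}, Duke Math. J. 126 (2005).
\bibitem[Ch2]{Ch2} G. Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, LMS Lecture Note Ser. 414 (2014).
\bibitem[DP]{DP} P. Deligne and G. Pappas, \emph{Singularit\'es des espaces de modules de Hilbert, en les caract\'eristiques divisant le discriminant}, Compositio Math. 90 (1994).
\bibitem[DR]{DR} P. Deligne and K. Ribet, \emph{Values of abelian $L$-functions at negative integers over totally real fields}, Invent. Math. 59 (1980).
\bibitem[DPS]{DPS} G. Dospinescu, V. Pa\v{s}k\=unas and B. Schraen, \emph{Gelfand--Kirillov dimension and the $p$-adic Jacquet--Langlands correspondence}, arXiv:2201.12922.
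\bibitem[DL]{DL} A. Dotto and B. V. Le Hung, \emph{Gelfand--Kirillov dimension and mod $p$ cohomology for inner forms of $\GL_2$}, arXiv:2604.15164.
\bibitem[DT]{DT} A. Dotto and J. Thorne, \emph{On the modularity of residually reducible Galois representations of rank 2}, arXiv:2610.41764.
\bibitem[Em1]{Em1} M. Emerton, \emph{On the interpolation of systems of eigenvalues attached to automorphic Hecke eigenforms}, Invent. Math. 164 (2006).
\bibitem[Em2]{Em2} M. Emerton, \emph{Local-global compatibility in the $p$-adic Langlands programme for $\GL_{2/\Q}$}, preprint, 2011.
\bibitem[EP]{EP} M. Emerton and V. Pa\v{s}k\=unas, \emph{On the density of supercuspidal points of fixed regular weight in local deformation rings and global Hecke algebras}, J. \'Ec. polytech. Math. 7 (2020).
\bibitem[GN]{GN} T. Gee and J. Newton, \emph{Patching and the completed homology of locally symmetric spaces}, J. Inst. Math. Jussieu 21 (2022).
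\bibitem[How]{How} S. Howe, \emph{The spectral $p$-adic Jacquet--Langlands correspondence and a question of Serre}, arXiv:1806.06807.
\bibitem[Jar]{Jar} F. Jarvis, \emph{Mazur's principle for totally real fields of odd degree}, Compositio Math. 116 (1999).
\bibitem[KM]{KM} N. Katz and B. Mazur, \emph{Arithmetic moduli of elliptic curves}, Ann. of Math. Studies 108, 1985.
\bibitem[MS]{MS} J. Manning and J. Shotton, \emph{Ihara's lemma for Shimura curves over totally real fields via patching}, arXiv:1907.06043.
\bibitem[Ne1]{Ne1} J. Newton, \emph{Completed cohomology of Shimura curves and a $p$-adic Jacquet--Langlands correspondence}, Math. Ann. 355 (2013); arXiv:1107.0923.
\bibitem[Ne2]{Ne2} J. Newton, \emph{Level raising for $p$-adic Hilbert modular forms}, arXiv:1409.6533.
\bibitem[Pan]{Pan} L. Pan, \emph{The Fontaine--Mazur conjecture in the residually reducible case}, J. Amer. Math. Soc. 35 (2022).
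\bibitem[Raj]{Raj} A. Rajaei, \emph{On the levels of mod $\ell$ Hilbert modular forms}, J. reine angew. Math. 537 (2001).
\bibitem[Rap]{Rap} M. Rapoport, \emph{Compactifications de l'espace de modules de Hilbert--Blumenthal}, Compositio Math. 36 (1978).
\bibitem[Rib]{Rib} K. Ribet, \emph{On modular representations of $\Gal(\overline\Q/\Q)$ arising from modular forms}, Invent. Math. 100 (1990).
\bibitem[Sai]{Sai} T. Saito, \emph{Hilbert modular forms and $p$-adic Hodge theory}, Compositio Math. 145 (2009).
\bibitem[Sch]{Sch} P. Scholze, \emph{On the $p$-adic cohomology of the Lubin--Tate tower}, Ann. Sci. \'Ec. Norm. Sup. 51 (2018).
\bibitem[Ser]{Ser} J.-P. Serre, \emph{Two letters on quaternions and modular forms (mod $p$)}, Israel J. Math. 95 (1996).
\bibitem[Shi]{Shi} G. Shimura, \emph{The special values of the zeta functions associated with Hilbert modular forms}, Duke Math. J. 45 (1978).
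\bibitem[Tay]{Tay} R. Taylor, \emph{On Galois representations associated to Hilbert modular forms}, Invent. Math. 98 (1989).
\bibitem[Var]{Var} Y. Varshavsky, \emph{$p$-adic uniformization of unitary Shimura varieties II}, J. Differential Geom. 49 (1998).
\end{thebibliography}
\end{document}
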